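\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}

\title[Singular polynomials and the cohomology of Grassmannians]{Singular polynomials, subalgebras and endomorphisms of the cohomology of Grassmannians}
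\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Reiner and Tudose on the Hilbert series of the subalgebra generated by the first $m$ Chern classes in the cohomology of a Grassmannian. The formula also holds for a one-parameter deformation of this ring. The proof uses the projection from vector-valued to scalar polynomials defined by a family of singular polynomials for the hyperoctahedral group. Combining the formula with an evaluation at roots of unity, we prove O'Neill's conjecture on the endomorphisms of the rational cohomology ring, and we determine which complex Grassmannians have the fixed point property.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Polynomials annihilated by every Dunkl operator are called \emph{singular}. Colmenarejo, Dunkl and Luque \cite{CDL} start from singular polynomials spanning a representation of the symmetric group, and substitute them for the basis vectors of that representation. The resulting projection from vector-valued to scalar polynomials commutes with the Dunkl operators, so its invariant part carries information about symmetric polynomials. They use it to study highest weight Jack and Macdonald polynomials. Here we apply the same idea to the cohomology ring $R$ of the Grassmannian $\Gr(\ell,k+\ell)$ of $\ell$-planes in $\C^{k+\ell}$.

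Let $R^m$ be the subalgebra of $R$ generated by the first $m$ Chern classes of the tautological bundle. Reiner and Tudose \cite{RT} conjectured in 2003 that, for $m\le\min(k,\ell)$,
\begin{equation}\label{eq:RT}
\Hilb(R^m)=1+\sum_{s=1}^{m}T_s,\qquad
T_s:=q^s\qb{k}{s}\sum_{j=0}^{\ell-s}q^{j(k-s+1)}\qb{s+j-1}{j}.
\end{equation}
To our knowledge, this was known in general only for $m=1$ and $m=\min(k,\ell)$. We prove it for all $m$ in Theorem \ref{thm:RT}. The relations of $R$ are the invariant part of the image of a projection as above. This gives an algebra of differential forms over $R$, and from it we build a linear resolution of a sheaf on $\PP^m$ whose space of sections is dual to $R^m$.

The motivation for \eqref{eq:RT} was an older conjecture, going back to O'Neill \cite{ON}, which describes all graded endomorphisms of the rational cohomology ring. Hoffman \cite{Hof} proved it for endomorphisms that do not kill the first Chern class. We prove the whole conjecture in Theorem \ref{thm:end}. Hoffman's case is recovered with the help of \eqref{eq:RT}. The remaining case needs a separate argument at roots of unity, which does not involve singular polynomials.

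\vspace{0.3cm}

Section \ref{sec:rep} fixes the notation for partitions, for the ring $R$ and for the Dunkl operators. Section \ref{sec:vec} constructs the singular polynomials, the projection and the differential forms. Section \ref{sec:filt} opens with a discussion of earlier work on both conjectures and then proves \eqref{eq:RT}. Section \ref{sec:end} contains the classification of the endomorphisms and its application to fixed points. Section \ref{sec:concl} lists some questions that we leave open.

\section{Representation theory}\label{sec:rep}

Throughout, $k$ and $\ell$ are positive integers and $n=k+\ell$. Operators act on the left.

\subsection{Partitions and $q$-series}
Let $\cB$ be the set of partitions with at most $\ell$ parts, each at most $k$. The \emph{Durfee size} of a partition is $\delta(\mu)=\#\{i:\mu_i\ge i\}$, and $\mu$ is a \emph{hook} if $\delta(\mu)=1$. The hooks in $\cB$ have size at most $n-1$.

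We write $(a;q)_s=\prod_{j=0}^{s-1}(1-aq^j)$ and $\qb{a}{b}$ for the Gaussian binomial coefficient. The Hilbert series of a graded space $M$ is $\Hilb(M)=\sum_j q^j\dim M_j$. We use the $q$-binomial theorem and the $q$-Chu--Vandermonde identity in the forms
\begin{equation}\label{eq:qid}
\frac1{(z;q)_s}=\sum_{j\ge0}\qb{s+j-1}{j}z^j\quad(s\ge1),\qquad
(ab;q)_k=\sum_{s=0}^k\qb{k}{s}b^s(a;q)_s(b;q)_{k-s}.
\end{equation}

\subsection{The cohomology ring and its deformations}\label{ss:ring}
Let $\Lambda$ be the ring of symmetric polynomials in $x_1,\dots,x_\ell$ over $\C$, with its usual elements $e_j,h_j,p_j,s_\mu$ \cite{Mac}. For $\theta\in\C$, put
\[
A(w)=\prod_{i=1}^\ell(1+x_iw),\qquad B(w)=A(w)^\theta=\sum_{j\ge0}b_jw^j .
\]

\begin{defi}
The parameter $\theta$ is \emph{admissible} if $\theta\ne u/v$ for all integers $0\le u\le k$ and $1\le v\le\ell$. For such $\theta$, we set $R=\Lambda/(b_j:j>k)$. We denote by $R^m$ the subalgebra of $R$ generated by $e_1,\dots,e_m$, or equivalently by $p_1,\dots,p_m$.
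\end{defi}

The value $\theta=-1$ is admissible. It gives $b_j=(-1)^jh_j$ and
\[
R=\Lambda/(h_{k+1},\dots,h_n)=H^*(\Gr(\ell,n);\C),
\]
with cohomological degrees divided by two. In this case, the $s_\mu$ with $\mu\in\cB$ form a basis of $R$ and the other Schur polynomials vanish in $R$. We write $\int$ for the coefficient of the top class $s_{(k^\ell)}$. The pairing $\int fg$ is perfect. The hard Lefschetz theorem says that $e_1^{k\ell-2j}:R_j\to R_{k\ell-j}$ is bijective for $2j\le k\ell$.

\subsection{The hyperoctahedral group and its Dunkl operators}
Let $W$ be the group of signed permutations of $y_1,\dots,y_\ell$, acting on $\cP=\C[y_1,\dots,y_\ell]$. We set $x_i=y_i^2$, so that $\cP^W=\Lambda$, and we give $y_i$ the degree $\frac12$. Let $V$ be the reflection representation, with a basis $v_1,\dots,v_\ell$ that transforms like $y_1,\dots,y_\ell$.

Each reflection $\sigma\in W$ has a root $\alpha_\sigma$, to which we attach a parameter:
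\[
\kappa_\sigma=-\theta\ \text{ if }\alpha_\sigma=y_i\pm y_j,\qquad
\kappa_\sigma=\theta(\ell-1)-k-\tfrac12\ \text{ if }\alpha_\sigma=y_i .
\]
With $\partial_j=\partial/\partial y_j$, the \emph{Dunkl operators} \cite{Dun} on $\cP$ and on the space $\cP\otimes V$ of \emph{vector-valued polynomials} are
\begin{align*}
\cD_jf&=\partial_jf+\sum_\sigma\kappa_\sigma(\partial_j\alpha_\sigma)\frac{f-\sigma f}{\alpha_\sigma},\\
\mathbf D_j(f\otimes v)&=\partial_jf\otimes v+\sum_\sigma\kappa_\sigma(\partial_j\alpha_\sigma)\frac{f-\sigma f}{\alpha_\sigma}\otimes\sigma v .
\end{align*}
The identity $fg-\sigma(fg)=f(g-\sigma g)+(f-\sigma f)\sigma g$ gives the product rule
\begin{equation}\label{eq:prod}
\cD_j(fg)=f\,\cD_jg+(\partial_jf)g+\sum_\sigma\kappa_\sigma(\partial_j\alpha_\sigma)\frac{f-\sigma f}{\alpha_\sigma}\,\sigma g .
\end{equation}

\section{Vector-valued polynomials}\label{sec:vec}

In this section and the next one, $\theta$ is any admissible parameter.

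\subsection{Singular polynomials and the projection}
Put $\phi_i=(1+x_iw)^{-1}$, and let $[w^k]$ denote the coefficient of $w^k$. We define
\[
g_i=[w^k]\,y_i\phi_iB(w),\qquad 1\le i\le\ell .
\]
These polynomials are homogeneous of degree $k+\frac12$, and $v_i\mapsto g_i$ is $W$-equivariant. For instance, if $\theta=-1$, then $g_i=\frac{(-1)^k}{2}\partial_ih_{k+1}$. They belong to a family found by Chmutova and Etingof \cite{CE}. We include the verification for our normalization.

\begin{prop}\label{prop:sing}
The polynomials $g_1,\dots,g_\ell$ are singular.
\end{prop}

\begin{proof}
We have $\partial_jB=2\theta wy_j\phi_jB$ and
\[
y_i\phi_i\pm y_j\phi_j=(y_i\pm y_j)(1\pm y_iy_jw)\phi_i\phi_j .
\]
Since $B$ is invariant, \eqref{eq:prod} gives $\cD_j(y_i\phi_iB)=B\,\cD_j(y_i\phi_i)+y_i\phi_i\,\partial_jB$. For $j\ne i$, we get $\cD_j(y_i\phi_i)=-2\theta wy_iy_j\phi_i\phi_j$, and the two terms cancel. For $j=i$,
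\begin{align*}
\cD_i(y_i\phi_i)&=\phi_i\Big(2\phi_i-1-2\theta\sum_{j\ne i}\phi_j+2\theta(\ell-1)-2k-1\Big),\\
y_i\phi_i\,\partial_iB&=2\theta\phi_i(1-\phi_i)B .
\end{align*}
Hence
\[
\cD_i(y_i\phi_iB)=2\phi_iB\Big(\phi_i-1+\theta\sum_j(1-\phi_j)-k\Big)=2(w\partial_w-k)(\phi_iB).
\]
The coefficient of $w^k$ in this series is zero.
\end{proof}

The next statement is the analogue for $W$ of \cite[Proposition 3.6]{CDL}, and it has the same proof.

\begin{prop}\label{prop:rho}
The projection $\rho:\cP\otimes V\to\cP$, $f\otimes v_i\mapsto fg_i$, is $W$-equivariant and satisfies $\rho\,\mathbf D_j=\cD_j\,\rho$. In particular, its image $J=(g_1,\dots,g_\ell)$ is stable under the Dunkl operators.
\end{prop}

\begin{proof}
Take $g=g_i$ in \eqref{eq:prod}. The first term vanishes by Proposition \ref{prop:sing}. The other terms add up to $\rho\,\mathbf D_j(f\otimes v_i)$.
\end{proof}

\subsection{The invariant part of the image}
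Let $L=\cP/J$.

\begin{prop}\label{prop:inv}
We have $J^W=(b_j:j>k)$, so that $L^W=R$. Moreover, $L$ is finite dimensional, and $g_1,\dots,g_\ell$ is a regular sequence.
\end{prop}

\begin{proof}
By averaging, $J^W=\rho((\cP\otimes V)^W)$. An invariant element $\sum f_i\otimes v_i$ is determined by $f_1$, which can be any element of $y_1\Lambda[x_1]$. Thus $J^W$ is generated by the sums $\gamma_a=\sum_ix_i^ay_ig_i$ with $a\ge0$.

Let $B_+=\sum_{j>k}b_jw^j$. The part of $\phi_iB$ of order at least $k$ in $w$ equals $\phi_i\big(B_++w^k[w^k]\phi_iB\big)$, as one sees by multiplying it by $1+x_iw$. Keeping the terms of order greater than $k$ in $wB'=\theta\sum_ix_iw\phi_iB$, we obtain
\[
wB_+'-\theta\Big(\sum_ix_iw\phi_i\Big)B_+=\theta w^{k+1}\sum_{a\ge0}(-w)^a\gamma_a .
\]
Therefore $(-1)^a\theta\gamma_a\equiv(k+1+a)b_{k+1+a}$ modulo $b_{k+1},\dots,b_{k+a}$. Since $\theta\ne0$, the first claim follows.

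At a common zero $y\ne0$ of the $g_i$, the series $B$ is therefore a polynomial of degree at most $k$, while $A$ has a root of some multiplicity $v$ with $1\le v\le\ell$. The equation $B'/B=\theta A'/A$ shows that $B$ vanishes there to order $\theta v$. So $\theta v\in\{0,\dots,k\}$, contrary to admissibility. The origin is thus the only common zero, which proves the remaining claims.
\end{proof}

Consequently, the Koszul complex that begins with $\rho$,
\begin{equation}\label{eq:kos}
0\to\cP\otimes\ext{\ell}V\to\cdots\to\cP\otimes\ext2V\to\cP\otimes V\xrightarrow{\ \rho\ }\cP,
\end{equation}
is a $W$-equivariant resolution of $L$ by spaces of vector-valued polynomials. Resolutions of this kind are studied in \cite{CE,EGL}.

\subsection{Invariant differential forms}
Let $E^i\cong\ext iV$ be the space of $i$-forms in $dy_1,\dots,dy_\ell$ with constant coefficients, where $dy_j$ has degree $\frac12$. We set
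\[
\Omega^i=(L\otimes E^i)^W .
\]
Then $\Omega=\bigoplus_i\Omega^i$ is a finite dimensional algebra with $\Omega^0=R$. In type $A$, such algebras and the operators below appear in connection with knot homology \cite{Gor,GORS}.

\begin{lem}\label{lem:d}
The exterior derivative induces a differential $d$ on $\Omega$, whose cohomology consists of the constants.
\end{lem}

\begin{proof}
Let $\eta\in(\cP\otimes E^i)^W$, and let the Dunkl operators act on its coefficients. Then
\[
\sum_jdy_j\wedge\cD_j\eta=d\eta+\sum_\sigma\frac{\kappa_\sigma}{\alpha_\sigma}\,d\alpha_\sigma\wedge\big(\eta-(\sigma\otimes1)\eta\big).
\]
By invariance, $(\sigma\otimes1)\eta=(1\otimes\sigma)\eta$. Since $\sigma$ acts trivially on constant forms modulo $d\alpha_\sigma$, every term of the last sum is zero. So $d=\sum_jdy_j\wedge\cD_j$ on invariant forms. By Proposition \ref{prop:rho}, $d$ preserves $(J\otimes E)^W$, and it descends to $\Omega$.

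The contraction $\iota$ with $\sum y_j\partial_j$ is $\cP$-linear and equivariant, so it also descends. The operator $d\iota+\iota d$ is multiplication by twice the degree. This gives the second claim.
\end{proof}

For $c\ge0$, put $L_c=\cP/(y_1^{2c+1},\dots,y_\ell^{2c+1})$. A basis of $(L_c\otimes E^i)^W$ is obtained by symmetrizing products with one factor for each variable. Of these factors, $\ell-i$ have the form $y^{2a}$ with $0\le a\le c$. The other $i$ have the form $y^{2a-1}dy$ with $1\le a\le c$, and their exponents are \emph{distinct}. We use this description twice.

\begin{lem}\label{lem:hilb}
With $T_0=1$ and $T_s$ as in \eqref{eq:RT},
\[
\sum_iu^i\Hilb(\Omega^i)=\sum_{s=0}^{\min(k,\ell)}(-u;q)_s\,T_s .
\]
\end{lem}

\begin{proof}
By \eqref{eq:kos}, $L$ has the same graded $W$-character as $L_k$. By the description above, the left side is the coefficient of $z^\ell$ in $(-uzq;q)_k/(z;q)_{k+1}$. The second identity of \eqref{eq:qid}, with $a=-u$ and $b=zq$, gives
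\[
\frac{(-uzq;q)_k}{(z;q)_{k+1}}=\sum_{s=0}^k(-u;q)_s\qb{k}{s}\frac{(zq)^s}{(1-z)(zq^{k-s+1};q)_s}.
\]
We extract the coefficient of $z^\ell$ by the first identity of \eqref{eq:qid}.
\end{proof}

The following vanishing statement is the main step towards \eqref{eq:RT}.

\begin{prop}\label{prop:van}
Let $K\supseteq\C$ be a field, and let $\omega=\sum_{j=r}^mt_j\,dp_j$, where $r\ge1$, $t_j\in K$ and $t_r\ne0$. The complex $(\Omega\otimes K,\ \omega\wedge{})$ has no cohomology in form degree $i\ge r$.
\end{prop}

\begin{proof}
We have $\omega=\sum_jy_j^{2r-1}U(x_j)\,dy_j$ for a polynomial $U$ with $U(0)=2rt_r\ne0$. Each $U(x_j)$ is a unit in the local ring $L\otimes K$. The substitution $dy_j\mapsto U(x_j)dy_j$ is therefore a $W$-equivariant automorphism of $L\otimes E\otimes K$. So we may assume that $\omega=\sum_jy_j^{2r-1}dy_j$ and $K=\C$.

Consider the double complex $\cP\otimes\ext aV\otimes E^b$, placed in total degree $b-a$, with the differential of \eqref{eq:kos} and with $\omega\wedge{}$. The first differential has cohomology only for $a=0$, where it is $L\otimes E^b$. So the total cohomology is that of $(L\otimes E,\omega\wedge{})$.

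The second differential is the Koszul differential of the regular sequence $(y_j^{2r-1})$. It has cohomology only for $b=\ell$, where it is $L_{r-1}\otimes\ext aV\otimes E^\ell$. Now $\ext{\ell-i}V\otimes E^\ell\cong E^i$ as $W$-modules. Taking invariants, we see that $H^i(\Omega,\omega\wedge{})$ is a subquotient of $(L_{r-1}\otimes E^i)^W$. This space is zero for $i\ge r$, because there are only $r-1$ odd exponents to choose from.
\end{proof}

\section{The filtration by the degrees of the generators}\label{sec:filt}

\subsection{Where the filtration comes from}
Take $\theta=-1$ for this discussion. For every scalar $\lambda$, the \emph{Adams endomorphism} $\psi_\lambda$ of $R$ multiplies $R_j$ by $\lambda^j$. When $k=\ell$, there is also the involution $\varpi$ that exchanges $e_j$ and $h_j$. The conjecture that originates in O'Neill's work on fixed points \cite{ON} says that, over $\mathbb Q$, these maps generate all graded ring endomorphisms.

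Glover and Homer \cite{GH} proved this when $\ell\le3$, and when $k$ is at least of the order of $2\ell^2$. Hoffman \cite{Hof} classified the endomorphisms $\varphi$ with $\varphi(e_1)\ne0$. What remained was to show that $\varphi(e_1)=0$ forces $\varphi$ to vanish in positive degrees. We are not aware of an earlier proof of this for all $k$ and $\ell$.

Reiner and Tudose \cite{RT} observed that Hoffman's proof becomes much shorter if $R^m$ fills up $R$ in high degrees. They stated \eqref{eq:RT} as the strongest of a chain of conjectures leading to this property. For $m=1$, the formula says that $e_1^{k\ell}\ne0$. For $m=\min(k,\ell)$, it is a $q$-binomial identity. The right side of \eqref{eq:RT} was later interpreted in terms of $k$-conjugation of partitions in \cite{PJ}, where conjectural bases and a Lagrangian analogue were also proposed.

The conjecture has an elementary form, coming from $p_\nu=\sum_\mu\chi^\mu(\nu)s_\mu$. In the character table of the symmetric group on $j$ letters, keep the rows $\mu\in\cB$ and the columns $\nu$ with $\nu_1\le m$. The rank of this matrix is $\dim R^m_j$.

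\subsection{A linear complex on projective space}
We return to an arbitrary admissible $\theta$ and fix $m\ge1$. Let $t_0,\dots,t_m$ be homogeneous coordinates on $\PP^m$. The operator
\[
d_t=t_0\,d+\sum_{j=1}^mt_j\,dp_j\wedge{}
\]
on $\Omega$ has square zero. Its transpose defines a complex of vector bundles on $\PP^m$,
\[
\cC:\quad\cdots\to(\Omega^2)^*\otimes\cO(-2)\to(\Omega^1)^*\otimes\cO(-1)\to(\Omega^0)^*\otimes\cO .
\]
Let $\cF$ be the cokernel of the last map. We give $t_j$ the weight $j$, and we give the dual of the part of $\Omega$ of degree $e$ the weight $e$. Then $\cC$ is $\C^\times$-equivariant.

This is an instance of the Bernstein--Gelfand--Gelfand construction \cite{EFS}. A similar passage from the vanishing of cohomology to a linear resolution is used in \cite{LP}. We need the acyclicity lemma of Peskine and Szpiro \cite{PS} in the following form. \emph{Let $0\to F_s\to\cdots\to F_0$ be a complex of finitely generated free modules over a Noetherian local ring of depth at least $s$. If its homology in positive degrees has finite length, then this homology is zero.}

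\begin{prop}\label{prop:res}
The complex $\cC$ is a resolution of $\cF$, and $\cF$ is torsion free. On the chart $t_0=1$, the map
\begin{equation}\label{eq:per}
R^*\to\C[t_1,\dots,t_m],\qquad\xi\mapsto\xi\big(e^{-P}\big),\quad\text{where }P=\sum_{j=1}^mt_jp_j,
\end{equation}
induces an isomorphism of $\cF$ with the structure sheaf.
\end{prop}

\begin{proof}
The element $P$ is nilpotent, and $d_t=e^{-P}\circ d\circ e^P$ on the chart $t_0=1$. By Lemma \ref{lem:d}, $d_t$ is split exact there, except for its kernel in form degree $0$, which is spanned by $e^{-P}$. Transposing, we get all the claims on this chart.

Now let $\mathfrak p$ be a point of the scheme $\PP^m$, closed or not, at which $t_0=\dots=t_{r-1}=0$ and $t_r\ne0$, with $r\ge1$. The regular local ring $\cO_{\mathfrak p}$ has dimension at least $r$. By Proposition \ref{prop:van}, the fibre of $\cC$ at $\mathfrak p$ has no homology in degrees $\ge r$. After splitting off a contractible summand, $\cC_{\mathfrak p}$ is therefore a free complex of length at most $\dim\cO_{\mathfrak p}-1$.

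Suppose that $\cC$ has homology in positive degrees, and let $\mathfrak p$ be a generic point of the support of this homology. Then $t_0$ vanishes at $\mathfrak p$, and the acyclicity lemma gives a contradiction. So $\cC$ is a resolution.

It follows that $\cF_{\mathfrak p}$ has projective dimension less than $\dim\cO_{\mathfrak p}$ at every point $\mathfrak p$ of the hyperplane $t_0=0$. By the Auslander--Buchsbaum formula, no such point is associated to $\cF$. Hence $\cF$ is torsion free.
\end{proof}

\begin{cor}\label{cor:sec}
We have $H^j(\PP^m,\cF)=0$ for $j>0$, and $H^0(\PP^m,\cF)\cong(R^m)^*$ as graded spaces.
\end{cor}

\begin{proof}
For $i\ge1$, let $\mathcal Z_i$ be the image of $\cC_i$ in $\cC_{i-1}$. On $\PP^m$, we have $H^j(\cO(-i))=0$ for $j\ge i\ge1$. Descending induction on $i$, with the sequences $0\to\mathcal Z_{i+1}\to\cC_i\to\mathcal Z_i\to0$, gives $H^j(\mathcal Z_i)=0$ for $j\ge i$. The case $i=1$ shows that $\cF$ has no higher cohomology and that $R^*\to H^0(\cF)$ is onto.

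Since $\cF$ is torsion free, its sections are determined by their restrictions to the chart $t_0=1$. So $H^0(\cF)$ is the image of \eqref{eq:per}. The coefficients of $e^{-P}$ are nonzero multiples of the monomials in $p_1,\dots,p_m$. Thus the kernel of \eqref{eq:per} is the annihilator of $R^m$.
\end{proof}

\subsection{The Hilbert series}

\begin{thm}\label{thm:RT}
For all $k,\ell,m\ge1$ and every admissible $\theta$,
\[
\Hilb(R^m)=\sum_{s=0}^{\min(m,k,\ell)}T_s .
\]
In particular, the conjecture \eqref{eq:RT} of Reiner and Tudose is true.
\end{thm}

\begin{proof}
Let $\chi$ be the $\mathbb Z[q^{\pm1}]$-linear functional on $\mathbb Z[q^{\pm1}][u]$ that sends $(-u)^i$ to the equivariant Euler characteristic of $\cO(-i)$. By Proposition \ref{prop:res}, Corollary \ref{cor:sec} and Lemma \ref{lem:hilb},
\[
\Hilb(R^m)=\chi\Big(\sum_iu^i\Hilb(\Omega^i)\Big)=\sum_sT_s\,\chi\big((-u;q)_s\big).
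\]
For $s\le m$, the polynomial $(-u;q)_s$ represents the Koszul complex of $t_0,\dots,t_{s-1}$. This complex resolves the structure sheaf of a nonempty linear subspace, so $\chi((-u;q)_s)=1$. For $s>m$, the polynomial $(-u;q)_s$ is a multiple of $(-u;q)_{m+1}$. The Koszul complex of $t_0,\dots,t_m$ and all its twists are exact on $\PP^m$, so $\chi((-u;q)_s)=0$.
\end{proof}

For instance, if $k=\ell=3$ and $m=2$, we obtain
\[
\Hilb(R^2)=1+q+2q^2+2q^3+3q^4+3q^5+3q^6+2q^7+q^8+q^9 .
\]

\begin{cor}\label{cor:sat}
Let $1\le m\le\min(k,\ell)$.
\begin{enumerate}
\item We have $R^m_j=R_j$ for all $j>k\ell-m(m+1)$.
\item The first algebraic relation between $e_1,\dots,e_m$ in $R$ has degree $m+(k-m+1)(\ell-m+1)$, and it is unique up to a scalar.
\end{enumerate}
\end{cor}

\begin{proof}
Since $R=R^\ell$, we have $\Hilb(R)-\Hilb(R^m)=\sum_{s>m}T_s$. The degree of $T_s$ is $k\ell-s(s-1)$, which proves (1).

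If we let $j$ run to infinity in \eqref{eq:RT}, then $T_s$ becomes $q^s/(q;q)_s$. The lowest term that is added is $q^{s+(k-s+1)(\ell-s+1)}$, and this exponent decreases strictly with $s$ for $1\le s\le\min(k,\ell)$. Since $\sum_{s=0}^mq^s/(q;q)_s=1/(q;q)_m$, we get (2).
\end{proof}

\section{Endomorphisms and special points}\label{sec:end}

In this section $\theta=-1$. We assume that $\ell\le k$, which is no loss of generality. An \emph{endomorphism} means a graded algebra endomorphism.

\subsection{Evaluation at roots of unity}
Let $\cS$ be the set of $\ell$-element sets of $n$-th roots of unity. Every element of $\Lambda$ defines a function on $\cS$. The set $\cS$ is the spectrum of the quantum cohomology ring at a fixed value of the quantum parameter \cite{ST,Ri}, and the involution in the next lemma is studied in \cite{Po}. We give direct proofs of the facts that we need.

\begin{lem}\label{lem:pts}
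\
\begin{enumerate}
\item On $\cS$, we have $h_{k+1}=\dots=h_{n-1}=0$ and $h_n=1$. Conversely, suppose that $h_{k+1}=\dots=h_{n-1}=0$ and $h_n=\gamma$ at $x\in\C^\ell$. If $\gamma=0$, then $x=0$. If $\gamma=1$, then $\{x_1,\dots,x_\ell\}\in\cS$.
\item The $s_\mu$ with $\mu\in\cB$ form a basis of the functions on $\cS$.
\item There is an involution $\mu\mapsto\mu^*$ of $\cB$ such that $\overline{s_\mu}=\pm s_{\mu^*}$ on $\cS$ and $|\mu^*|=n\,\delta(\mu)-|\mu|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On $\cS$, we have $\sum h_jw^j=C(w)/(1-w^n)$, where $C$ has degree $k$ and $C(0)=1$. Conversely, under the stated conditions,
\[
\prod_i(1-x_iw)\cdot\sum_{j\le k}h_jw^j=1-\gamma w^n ,
\]
because both sides have degree at most $n$ and they agree modulo $w^{n+1}$. If $\gamma=0$, both factors are constant. If $\gamma=1$, the first factor is a divisor of $1-w^n$ of degree $\ell$.

(2) Write $s_\mu=\det(x_i^{u_j})/\det(x_i^{\ell-j})$ with $u_j=\mu_j+\ell-j$. As $\mu$ runs over $\cB$, the set $\{u_j\}$ runs over the $\ell$-subsets of $\{0,\dots,n-1\}$. The numerators on $\cS$ are the entries of the $\ell$-th exterior power of an invertible Vandermonde matrix.

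(3) On $\cS$, we have $\overline{x_i}=x_i^{-1}$. So, up to sign, conjugation replaces each $u_j$ by the residue of $\ell-1-u_j$ modulo $n$. This residue is $\ell-1-u_j$ if $u_j<\ell$. It is $n+\ell-1-u_j$ for the $\delta(\mu)$ indices with $u_j\ge\ell$. Summing over $j$ gives the value of $|\mu^*|$.
\end{proof}

By (1) and (2), evaluation on $\cS$ identifies $R_j$ with the span of the functions $s_\mu$ with $\mu\in\cB$ and $|\mu|=j$, for each $j<n$. Let $\mathcal H\subset R$ be the span of the classes $s_\mu$ with $\mu$ a hook.

\begin{prop}\label{prop:hook}
Every endomorphism $\varphi$ of $R$ preserves $\mathcal H$. In particular, $\varphi(e_r)$ and $\varphi(e_rh_r)$ lie in $\mathcal H$ for all $r\ge1$.
\end{prop}

\begin{proof}
Lift $\varphi$ to an endomorphism $\Phi$ of the polynomial ring $\Lambda$. It preserves the ideal $(h_{k+1},\dots,h_n)$. For degree reasons, it also preserves $I=(h_{k+1},\dots,h_{n-1})$, and $\Phi(h_n)\equiv\gamma h_n$ modulo $I$ for some $\gamma\in\C$.

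For $S\in\cS$, let $F(S)$ be the unordered $\ell$-tuple such that $f(F(S))=\Phi(f)(S)$ for all $f\in\Lambda$. It satisfies the conditions of Lemma \ref{lem:pts}(1). If $\gamma=0$, then $F(S)=0$ for all $S$. So $\Phi(e_1),\dots,\Phi(e_\ell)$ vanish on $\cS$. Their degrees are less than $n$, hence $\varphi$ is zero in positive degrees, and the claim holds.

If $\gamma\ne0$, we compose $\varphi$ with an Adams endomorphism so as to have $\gamma=1$. Then $F$ maps $\cS$ to itself. Let $\mu\in\cB$ be a hook of size $j$, and write $\varphi(s_\mu)=\sum_{|\nu|=j}c_\nu s_\nu$. As functions on $\cS$,
\[
\sum_\nu\pm\overline{c_\nu}\,s_{\nu^*}=\overline{s_\mu\circ F}=\pm\,s_{\mu^*}\circ F=\pm\,\Phi(s_{\mu^*}).
\]
The right side has degree $|\mu^*|=n-j<n$. So $c_\nu\ne0$ implies $|\nu^*|=n-j$, that is, $\delta(\nu)=1$.

The last claim follows from $e_r=s_{(1^r)}$ and $e_rh_r=s_{(r,1^r)}+s_{(r+1,1^{r-1})}$.
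\end{proof}

\begin{lem}\label{lem:sq}
Let $2\le r\le\ell$, and let $f\in\mathcal H\cap R_r$ have real coefficients. If $f^2\in\mathcal H$, then $f=0$.
\end{lem}

\begin{proof}
Write $f=\sum_{a=0}^{r-1}c_as_{\eta_a}$ with $\eta_a=(a+1,1^{r-1-a})$. Fix $a,b\ge0$ with $a+b=r-2$, and put $\nu=(a+2,a+2,2^b)$. This partition has size $2r$, lies in $\cB$, and is not a hook.

The only hooks of size $r$ contained in $\nu$ are $\eta_a$ and $\eta_{a+1}$, with $b+2$ and $b+1$ rows. The skew shapes $\nu/\eta_a$ and $\nu/\eta_{a+1}$ are ribbons, also with $b+2$ and $b+1$ rows respectively.

The multiplicity of $s_\eta$ in the Schur function of a ribbon counts the standard tableaux of shape $\eta$ whose descent set is given by the rows of the ribbon \cite[Chapter 7]{St}. A standard tableau of hook shape is determined by its descent set. So exactly one hook occurs, with multiplicity one, and it has as many rows as the ribbon.

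The coefficient of $s_\nu$ in $f^2$ is therefore $c_a^2+c_{a+1}^2$. It vanishes for $0\le a\le r-2$, so every $c_a$ is zero.
\end{proof}

\subsection{The classification}

\begin{thm}\label{thm:end}
Every endomorphism $\varphi$ of $H^*(\Gr(\ell,k+\ell);\mathbb Q)$ has the form $\psi_\lambda$ or, if $k=\ell$, the form $\psi_\lambda\varpi$, with $\lambda\in\mathbb Q$. In particular, if $\varphi(e_1)=0$, then $\varphi$ vanishes in positive degrees.
\end{thm}

\begin{proof}
The case $\ell=1$ is clear, so let $\ell\ge2$. Write $\varphi(e_1)=\lambda e_1$.

Suppose first that $\lambda=0$. If $\varphi\ne\psi_0$, let $r$ be the least index with $f=\varphi(e_r)\ne0$. Then $2\le r\le\ell$. The relations $\sum_i(-1)^ie_ih_{j-i}=0$ give $\varphi(h_r)=\pm f$. By Proposition \ref{prop:hook}, both $f$ and $f^2=\pm\varphi(e_rh_r)$ lie in $\mathcal H$. This contradicts Lemma \ref{lem:sq}.

The case $\lambda\ne0$ is Hoffman's theorem, for which we now have a short proof. Composing with $\psi_{1/\lambda}$, we may assume that $\lambda=1$. Put $N=k\ell$. Then $\varphi$ fixes $e_1^N$, so it preserves $\int$. The elements $f\in R_2$ with $\int fe_1^{N-2}=0$ form a line. It is spanned by $Q=p_2-cp_1^2$, where
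\[
c=\frac{\int p_2p_1^{N-2}}{\int p_1^N}=\binom N2^{-1}\sum_{(i,j)\in(k^\ell)}(j-i)=\frac{k-\ell}{N-1}
\]
by Frobenius' formula for the character of a transposition. The hard Lefschetz theorem gives $\int Q^2e_1^{N-4}\ne0$, so $\varphi(Q)=\pm Q$.

If $\varphi(Q)=-Q$, then $4\varphi(e_2h_2)=p_1^4-(2cp_1^2-p_2)^2$. The coefficients of $s_{(2,2)}$ in $p_1^4$, $p_1^2p_2$ and $p_2^2$ are $2$, $0$ and $2$. So the coefficient of $s_{(2,2)}$ in $4\varphi(e_2h_2)$ is $-8c^2$. Proposition \ref{prop:hook} forces $c=0$, that is, $k=\ell$. Then $\varpi(Q)=-Q$, and we replace $\varphi$ by $\varphi\varpi$. In all cases, we may now assume that $\varphi$ is the identity on $R^2$.

We finish by the induction proposed in \cite{RT}. Suppose that $3\le m\le\ell$ and that $\varphi$ is the identity on $R^{m-1}$. The class $e_1^{N-2m}e_m$ has degree $N-m>N-m(m-1)$, so it lies in $R^{m-1}$ by Corollary \ref{cor:sat}(1). Hence $e_1^{N-2m}(\varphi(e_m)-e_m)=0$, and the hard Lefschetz theorem gives $\varphi(e_m)=e_m$.
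\end{proof}

\begin{remark}
The proof works over $\mathbb R$, but the statement is false over $\C$. For $k=\ell=2$, the class $f=h_2+\sqrt{-1}\,e_2$ has square zero. So $e_1\mapsto0$, $e_2\mapsto f$ defines an endomorphism.
\end{remark}

\begin{cor}
Every continuous self-map of $\Gr(\ell,k+\ell)$ has a fixed point if and only if $k\ell$ is even and $k\ne\ell$.
\end{cor}

\begin{proof}
Let $k\ne\ell$. By Theorem \ref{thm:end}, a self-map induces some $\psi_\lambda$ with $\lambda\in\mathbb Q$. Its Lefschetz number is the value of $\qb n\ell$ at $q=\lambda$. The zeros of this polynomial are roots of unity other than $1$, and $-1$ is a zero only when $k\ell$ is odd. So there is a fixed point if $k\ell$ is even.

The converse is classical. If $k=\ell$, the orthogonal complement has no fixed point. If $k\ell$ is odd, then $n$ is even, and a quaternionic structure on $\C^n$ preserves no subspace of odd dimension.
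\end{proof}

\section{Conclusion and perspective}\label{sec:concl}

The singular polynomials entered the proof of \eqref{eq:RT} in two ways. Through the projection, they allowed the exterior derivative to descend to $\Omega$. Through the resolution \eqref{eq:kos}, they reduced the vanishing of cohomology to a count of odd exponents. Neither step depends on the admissible value of $\theta$, which explains why the Hilbert series does not depend on it either.

Two questions from \cite{PJ} are not answered here. The first is whether the explicit families proposed there are bases of $R^m$, since our argument gives only the dimensions. The second is the analogue of \eqref{eq:RT} for the Lagrangian Grassmannian. The construction of Section \ref{sec:filt} makes sense for its algebra of differential forms, but we do not have a substitute for \eqref{eq:kos}. It would also be of interest to adapt Proposition \ref{prop:hook} to other homogeneous spaces with semisimple quantum cohomology.

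\end{document}
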